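\documentclass{lmcs}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xspace}
\usepackage{hyperref}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\FPC}{\ensuremath{\mathsf{FPC}}\xspace}
\newcommand{\LA}{\ensuremath{\mathsf{LA}^{\omega}}\xspace}
\newcommand{\Var}{\mathit{Var}}
\newcommand{\Row}{\mathit{Row}}
\newcommand{\Col}{\mathit{Col}}
\newcommand{\cell}[1]{\langle #1 \rangle}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vo}{\mathbf{o}}
\DeclareMathOperator{\ncrk}{ncrk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\inp}{in}
\DeclareMathOperator{\outp}{out}

\begin{document}

\title[The Descriptive Complexity of Noncommutative Rank]{The Descriptive Complexity of Noncommutative Rank Depends on the Characteristic}
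\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent The noncommutative rank of a symbolic matrix can be computed in polynomial time over the rationals and over every finite field. We ask whether it can also be computed by a query language that treats rows, columns and variables as unordered sets, and we answer this question in every characteristic. In characteristic zero, the noncommutative rank is definable in fixed-point logic with counting. In every positive characteristic, even nonsingularity is not definable in rank logic, nor in the infinitary logic that has all linear-algebraic operators over all finite fields. The previously known separation of this logic from polynomial time uses linear equations over the rings $\bbZ/2^i\bbZ$; ours uses a standard problem of linear algebra over one fixed finite field. The proof shows that generic coefficients let a linear system run a recursive computation with a bounded number of registers, and that the invertible-map game cannot follow this recursion.
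\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A symbolic matrix is a matrix $x_1A_1+\dots+x_mA_m$ whose entries are linear forms. Computing its rank is Edmonds' problem~\cite{Edm67}. If the variables commute, no deterministic polynomial-time algorithm is known. If they do not commute, the problem is in polynomial time, and it still includes bipartite matching, linear matroid intersection and identity testing for noncommutative rational formulas. The algorithms come in two kinds. In characteristic zero one can use operator scaling~\cite{Gur04,GGOW20}, which handles all rows, all columns and all variables alike. The algorithms that work over finite fields~\cite{IQS18,HH21} make arbitrary choices at every step.

Descriptive complexity makes it possible to ask whether such choices are necessary. A symbolic matrix is a ternary relation on variables, rows and columns, and its rank is a query on this relation. The standard choice-free language for such queries is fixed-point logic with counting (\FPC). It defines the ordinary rank over $\bbQ$~\cite{Hol10}, but not over finite fields~\cite{ABD09}. Rank logic~\cite{DGHL09,GP19} adds the missing operators. The infinitary logic \LA of Dawar, Gr\"adel and Pakusa~\cite{DGP19} goes further and adds every operator on tuples of matrices over a finite field that is invariant under simultaneous similarity. For a fixed number of variables, the noncommutative rank is itself such an operator. For an unordered set of variables, its definability was, as far as we know, not determined in any characteristic.

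In this article we determine it. We write $\ncrk_F(M)$ for the noncommutative rank of $M$ over a field $F$.

\begin{thm}\label{thm:main}
Let $F$ be a field.
\begin{enumerate}
\item If $F$ has characteristic zero, then $\ncrk_F$ is definable in \FPC.
\item If $F$ has positive characteristic, then the class of square symbolic matrices that have full noncommutative rank over $F$ is not definable in \LA. In particular, it is not definable in rank logic.
\end{enumerate}
\end{thm}

Thus the step from $\bbQ$ to a finite field, which for the ordinary rank is bridged by Gaussian elimination, cannot be bridged for the noncommutative rank by any combination of fixed points, counting and linear-algebraic operators. In this precise sense, operator scaling has no counterpart in positive characteristic. Our contributions are the following.
\begin{enumerate}
\item We give a version of operator scaling that uses only matrix products and entrywise rounding, and so runs in \FPC. As a consequence, \FPC defines linear matroid intersection over $\bbQ$.
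\item We construct structures that contain \emph{stacks}. A stack stores a long product of roots of unity. Linear equations in characteristic $p$ can push and pop its factors, but a few pebbles placed on stacks reveal only a few factors. We prove that the invertible-map game, in all characteristics, cannot distinguish two structures of this kind that differ in a global flow constraint.
\item We show that a symbolic matrix does distinguish them. The key observation is that multiplication by a generic matrix turns an unordered family of linear conditions into an equivalent ordered one. This lets a linear system call a subsystem recursively without indexing the callee's unknowns by the caller's registers.
\end{enumerate}

Section~\ref{sec:prelim} fixes the definitions and the known results that we use. Section~\ref{sec:zero} treats characteristic zero. Section~\ref{sec:families} introduces symmetric families of symbolic matrices. We prove that their members are indistinguishable in Section~\ref{sec:game}, and we build a family whose members have different ranks in Section~\ref{sec:system}. Section~\ref{sec:conclusions} lists what remains open.

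\subsection{Related work.}
The closest positive result is that of Anderson, Dawar and Holm~\cite{ADH15}, who define linear programming and maximum matching in \FPC. Our algorithm for characteristic zero is the gradient form of operator scaling, and its analysis follows the potential argument of Gurvits~\cite{Gur04}, Garg et al.~\cite{GGOW20} and B\"urgisser et al.~\cite{BFG19}. What we add there is only the definability.

The closest negative results are the separation of rank logic from polynomial time by Lichter~\cite{Lic23} and its extension to \LA by Dawar, Gr\"adel and Lichter~\cite{DGL23}. Both use Cai--F\"urer--Immerman structures~\cite{CFI92} over $\bbZ/2^i\bbZ$ with unbounded $i$, which are told apart by linear equations over these rings. Other choice-free formalisms have recently been separated from polynomial time or from isomorphism as well~\cite{Gka26,CPT26}. To our knowledge, none of these works concerns symbolic matrices.

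Several ingredients of our lower bound have earlier sources. The sum over patterns in Section~\ref{sec:same} is a version of Lichter's blurers~\cite{Lic23}. The use of semisimplicity in the other characteristics follows~\cite{DGP19}, and the function that we build on characters resembles the one in the degree lower bounds for Tseitin formulas~\cite{BGIP01}. That a tree can be easy for nested algebraic reasoning and hard for a single linear system is familiar from the separation of the polynomial calculus from Nullstellensatz~\cite{BCIP02}. The triangular maps that act on our stacks go back to Kaloujnine~\cite{Kal48}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Symbolic matrices.}
A \emph{symbolic matrix} $M$ is a finite structure whose universe is partitioned by three unary relations $\Var$, $\Row$ and $\Col$, with a ternary relation $R\subseteq\Var\times\Row\times\Col$. For $i\in\Var$ let $A_i$ be the $0/1$ matrix that has a $1$ at $(u,v)$ exactly when $(i,u,v)\in R$. We identify $M$ with $\sum_i x_iA_i$. Its \emph{noncommutative rank} $\ncrk_F(M)$ is its rank over the free skew field generated over $F$ by the $x_i$. The elements of $F$ are central in this skew field. A square matrix is \emph{nonsingular} if it has full noncommutative rank.

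We use three known facts.
\begin{enumerate}
\item[(F1)] \cite{Coh95,FR04} The rank $\ncrk_F(M)$ is the minimum of $|\Col|-\dim U+\dim\sum_iA_iU$ over all subspaces $U\subseteq F^{\Col}$. The same formula holds for a matrix $A_0+\sum_ix_iA_i$ with a constant term, with $A_0$ included in the sum. Hence a constant term $A_0$ may be replaced by $x_0A_0$ for a new variable $x_0$, and substituting scalars for variables does not increase the rank.
\item[(F2)] \cite{Coh95} The rank does not change when $F$ is extended. For our matrices it therefore depends only on the characteristic of $F$.
\item[(F3)] \cite{DM17} If an $n\times n$ symbolic matrix is nonsingular over $\bbQ$, then there are rational $n\times n$ matrices $N_i$ with $\det(\sum_iN_i\otimes A_i)\neq0$.
\end{enumerate}

The rank reduces to nonsingularity in the usual way. Let $M$ have $u$ rows and $v$ columns, and let $t\le\min(u,v)$. Put
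\[
M^{[t]}=\begin{pmatrix}M&X\\ Y&0\end{pmatrix},
\]
where $X$ has size $u\times(u-t)$, $Y$ has size $(v-t)\times v$, and their entries are distinct new variables.

\begin{lem}\label{lem:border}
The square matrix $M^{[t]}$ is nonsingular if and only if $\ncrk_F(M)\ge t$.
\end{lem}
\begin{proof}
If $\ncrk_F(M)<t$, then the first $u$ rows of $M^{[t]}$ have rank less than $u$. Otherwise $M$ has a nonsingular $t\times t$ submatrix. Substitute for the columns of $X$ the unit vectors of the other rows of $M$, and for the rows of $Y$ the unit vectors of its other columns. The result is nonsingular, and so is $M^{[t]}$ by (F1).
\end{proof}

\paragraph{Fixed-point logic with counting.}
We refer to~\cite{Ott97} for the definition of \FPC. An integer matrix with unordered index sets is represented by a relation that lists the bits of its entries, with bit positions in the number sort. In this representation \FPC can apply any polynomial-time function to the entries, and it can sum a definable unordered family of integers~\cite{BGS02,Hol10}. In particular it can multiply matrices. It can also iterate a definable operation polynomially often, provided that the numbers keep polynomial length.

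\paragraph{The invertible-map game.}
This game~\cite{DH17} is played with $k$ pairs of pebbles on two structures, which in this article always have the same universe $X$. For $P\subseteq X^\ell\times X^\ell$ let $I_P$ be its $0/1$ matrix, with rows and columns indexed by $X^\ell$. A round has three steps.
\begin{enumerate}
\item Spoiler chooses a prime $r$ and a number $\ell$ with $2\ell\le k$, and picks up $2\ell$ pairs of pebbles.
\item Duplicator chooses a partition of $X^\ell\times X^\ell$ for each structure, a bijection $f$ from the first partition to the second, and an invertible matrix $S$ over $\bbF_r$ such that $SI_P=I_{f(P)}S$ for every block $P$.
\item Spoiler chooses a block $P$ and places the pebbles on a tuple of $P$ in the first structure and on a tuple of $f(P)$ in the second.
\end{enumerate}
Duplicator loses if she cannot move or if the pebbles do not define a partial isomorphism. We write $M\equiv_kM'$ if she can play forever, starting with no pebbles placed. The following is all that we need about \LA, by which we always mean the logic with operators for all primes.

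\begin{thmC}[\cite{DGP19}]\label{thm:LA}
Every class of finite structures that is definable in \LA is closed under $\equiv_k$ for some $k$. This includes all classes definable in rank logic.
\end{thmC}

\section{From operator scaling to counting logic}\label{sec:zero}

This section proves the first part of Theorem~\ref{thm:main}. By (F2) we may work over $\bbQ$. The matrix $M^{[t]}$ is interpretable in $M$, with the new indices taken from the number sort. By Lemma~\ref{lem:border} it is therefore enough to define nonsingularity. Let $M=\sum_ix_iA_i$ be an $n\times n$ matrix with $m$ variables. We assume that $n\ge2$ and $M\ne0$, as the other cases are trivial.

We write $\|\cdot\|$ for the Frobenius norm. For invertible matrices $B$ and $C$, acting on rows and columns respectively, put $A_i'=BA_iC$ and
\[
s=\sum_i\|A_i'\|^2,\qquad
\mu=\frac1s\sum_iA_i'A_i'^{T}-\frac In,\qquad
\nu=\frac1s\sum_iA_i'^{T}A_i'-\frac In,\qquad
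\Phi=\frac{s}{|\det B\det C|^{2/n}}.
\]
The matrices $\mu$ and $\nu$ are symmetric, with trace zero and norm at most one. Let $\delta=1/(4n^2)$.

\begin{lem}\label{lem:certificates}
If $\|\mu\|\le\delta$ and $\|\nu\|\le\delta$ for some $B$ and $C$, then $M$ is nonsingular. If $M$ is nonsingular, then $\Phi\ge1/(mn^6)$ for all $B$ and $C$.
\end{lem}
\begin{proof}
Suppose that $M$ is singular. By (F1) there are subspaces $U$ and $U'$ with $\dim U'<\dim U$ and $A_i'U\subseteq U'$ for all $i$. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto them. Then $\sum_i\|A_i'\Pi\|^2\le\sum_i\|\Pi'A_i'\|^2$, that is,
\[
\frac{\dim U}{n}+\tr(\Pi\nu)\le\frac{\dim U'}{n}+\tr(\Pi'\mu).
\]
Hence $1/n\le\sqrt n\,(\|\mu\|+\|\nu\|)$, and the two norms cannot both be at most $\delta$.

Now suppose that $M$ is nonsingular. The determinant in (F3) has degree $n^2$ in the entries of the $N_i$, so it is a nonzero integer for some $N_i$ with entries in $\{0,\dots,n^2\}$. It follows that $|\det(\sum_iN_i\otimes A_i')|\ge|\det B\det C|^n$. The operator norm of this $n^2\times n^2$ matrix is at most $n^3\sum_i\|A_i'\|\le n^3\sqrt{ms}$. Therefore $|\det B\det C|^{2/n}\le n^6ms$.
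\end{proof}

Let $\tilde\mu$ be obtained by rounding each entry of $\mu$ down to a multiple of $2^{-e}$, where $e=O(\log n)$ is so large that $\|\tilde\mu-\mu\|\le\delta^2/100$. Define $\tilde\nu$ likewise.

\begin{lem}\label{lem:progress}
If $\|\mu\|>\delta$, then replacing $B$ by $(I-\tilde\mu/4)B$ decreases $\ln\Phi$ by at least $\delta^2/4$. The same holds if $\|\nu\|>\delta$ and $C$ is replaced by $C(I-\tilde\nu/4)$.
\end{lem}
\begin{proof}
By symmetry we treat only $\mu$. Let $\theta=\|\mu\|$ and $Q=\mu+I/n$. The matrix $Q$ is positive semidefinite with trace one, and $\tr(\mu Q)=\theta^2$. Since $\|\tilde\mu-\mu\|\le\theta^2/100$, we have $\tr(\tilde\mu Q)\ge0.99\,\theta^2$ and $\|\tilde\mu\|^2\le1.03\,\theta^2$. The replacement multiplies $s$ by
\[
1-\tfrac12\tr(\tilde\mu Q)+\tfrac1{16}\tr(\tilde\mu Q\tilde\mu)\le1-0.43\,\theta^2.
\]
The eigenvalues of $\tilde\mu/4$ lie in $[-\frac12,\frac12]$, where $\ln(1-x)\ge-x-x^2$. Moreover $|\tr\tilde\mu|\le\sqrt n\,\theta^2/100$. Thus $I-\tilde\mu/4$ is invertible and
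\[
-\tfrac2n\ln\det(I-\tilde\mu/4)\le\tfrac2n\bigl(\tfrac14|\tr\tilde\mu|+\tfrac1{16}\|\tilde\mu\|^2\bigr)\le0.07\,\theta^2.
\]
So $\ln\Phi$ decreases by at least $0.36\,\theta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Start with $B=I$ and $C=I$, where $\Phi\le mn^2$. Accept as soon as $\|\mu\|\le\delta$ and $\|\nu\|\le\delta$. Otherwise apply Lemma~\ref{lem:progress}, to $B$ if $\|\mu\|>\delta$ and to $C$ if not. Reject after more than $4\delta^{-2}\ln(m^2n^8)$ steps. At that point $\Phi<1/(mn^6)$, so both answers are correct by Lemma~\ref{lem:certificates}.

The values of $\mu$, $\nu$ and $\Phi$ do not change when $B$ or $C$ is multiplied by a nonzero scalar. We may therefore multiply each update matrix by $2^{e+2}$. Then $B$ and $C$ are integer matrices whose entries grow by $O(\log n)$ bits per step. A step consists of matrix products, unordered sums, and polynomial-time operations on single entries. The determinants occur only in the analysis. Hence the procedure is definable in \FPC.
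\end{proof}

The proof also applies to integer coefficients given in binary, since these only add a polynomial term to the initial value of $\ln\Phi$. For integer vectors $a_i$ and $b_i$, the noncommutative rank of $\sum_ix_ia_ib_i^T$ is the largest size of a set of indices on which both families are linearly independent. This follows from (F1) and the matroid intersection theorem; see~\cite{Lov89}. We obtain:

\begin{cor}
The size of a largest common independent set of two matroids represented by integer matrices over $\bbQ$ is definable in \FPC.
\end{cor}

\section{Symmetric families of symbolic matrices}\label{sec:families}

We now turn to characteristic $p>0$. The second part of Theorem~\ref{thm:main} is a consequence of Theorem~\ref{thm:LA} and the following statement, whose proof occupies the rest of the article.

\begin{thm}\label{thm:pair}
For every prime $p$ and every $k\ge2$ there are square symbolic matrices $M\equiv_kM'$ such that exactly one of them is nonsingular in characteristic $p$.
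\end{thm}

Fix $p$ and $k$. Let $q=3$ if $p=2$, and let $q=2$ otherwise. Put
\[
d=2q-1,\qquad \kappa=9k,\qquad \Delta=\kappa^2,
\]
and choose $L$ so large that
\begin{equation}\label{eq:L}
L>\kappa+\Delta\qquad\text{and}\qquad 3^L>2\Delta\,(2L+1)^{2\kappa(d+1)}.
\end{equation}
Let $\bbA=\bbZ/q^{L+1}\bbZ$, and let $\tau=q^L$, a nonzero element of $\bbA$. Let $\bbF$ be a finite field of characteristic $p$ that contains a primitive $q^{L+1}$-th root of unity $\zeta$.

\subsection{The base graph.}
Let $T$ be the complete $d$-ary tree whose leaves have depth $L$. We speak of \emph{nodes} of $T$ and of \emph{vertices} of the following directed graph $G=(W,E)$. There are $\Delta+1$ vertices \emph{over} each node. An edge leads from every vertex over a non-root node to every vertex over its parent. We write $E(v)$ for the set of edges at a vertex $v$, and $E_s$ for the set of edges with an endpoint over a node $s$. If at most $\Delta$ vertices are deleted, then a vertex remains over every node, and the remaining graph is connected when directions are ignored.

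Put $\varepsilon(v,e)=1$ if $e$ leaves $v$ and $\varepsilon(v,e)=-1$ if $e$ enters $v$. For $g\in\bbA^E$ define $\partial g\in\bbA^W$ by
\[
\partial g(v)=\sum_{e\in E(v)}\varepsilon(v,e)\,g_e.
\]
The values of $\partial g$ sum to zero. Conversely, a function with sum zero that is supported on a connected subgraph equals $\partial g$ for some $g$ supported on the edges of that subgraph.

\subsection{Cells and their symmetries.}
Rows, columns and variables will be named by tuples of \emph{cells}. There are three kinds.
\begin{itemize}
\item A \emph{value cell} is $\cell{e,a}$, where $e\in E$ and $a\in\bbA$.
\item A \emph{sum cell} is $\cell{v,J,a}$, where $v\in W$, $J\subseteq E(v)$ and $a\in\bbA$.
\item A \emph{stack cell} is $\cell{s}(e_1,u_1)\cdots(e_t,u_t)$, where $s$ is a node, $t\ge0$, the $e_i$ are distinct edges of $E_s$, and $u_i\in\bbF$.
\end{itemize}
The \emph{node} of a cell is the node under the tail of $e$, the node under $v$, or $s$, respectively.

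Let $g\in\bbA^E$, and let $\pi$ be any function that assigns an element $\pi(w,e)\in\bbF$ to each stack cell $w$ and each edge $e$. They define a permutation $\gamma$ of the cells:
\begin{align*}
\gamma\cell{e,a}&=\cell{e,\,a+g_e}, &
\gamma\cell{v,J,a}&=\Bigl\langle v,\,J,\,a+\sum_{e\in J}\varepsilon(v,e)g_e\Bigr\rangle,\\
\gamma\cell{s}&=\cell{s}, &
\gamma\bigl(w(e,u)\bigr)&=(\gamma w)\bigl(e,\;\zeta^{g_e}u+\pi(w,e)\bigr).
\end{align*}
These permutations form a group $\Gamma$, and $\gamma\mapsto g$ is a homomorphism. We write $\partial\gamma$ for $\partial g$. We identify $\bbA^E$ with the subgroup on which $\pi=0$. Note that the action of $g\in\bbA^E$ on a cell with node $s$ depends only on the restriction of $g$ to $E_s$.

Two stack cells \emph{fork at} $e$ if they begin with $w(e,u)$ and $w(e,u')$, for the same $w$ and for $u\ne u'$. Two cells fork at no more than one edge. The \emph{support} $D(\bar y)\subseteq W$ of a tuple $\bar y$ of cells consists of
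\begin{itemize}
\item the tail of $e$, for each value cell $\cell{e,a}$ in $\bar y$;
\item the vertex $v$, for each sum cell $\cell{v,J,a}$ in $\bar y$; and
\item the tail of each edge at which two stack cells of $\bar y$ fork.
\end{itemize}
Supports are invariant under $\Gamma$, and they can only grow when cells are added. A tuple of at most $\kappa$ cells has a support of size at most $\Delta$. For $D\subseteq W$, let $H_D\le\bbA^E$ be the group of all $g$ that vanish on every edge with an endpoint in $D$.

The next lemma expresses that stack cells reveal little, however long they are.

\begin{lem}\label{lem:support}
For every tuple $\bar y$ of cells there is $\eta\in\Gamma$ with $\partial\eta=0$ such that $H_{D(\bar y)}$ fixes $\eta\bar y$.
\end{lem}
\begin{proof}
Define $\eta$ by $g=0$ and the following $\pi$. If there is exactly one $u$ such that some stack cell of $\bar y$ begins with $w(e,u)$, put $\pi(w,e)=-u$. Otherwise put $\pi(w,e)=0$. Every entry $(e,u)$ of a stack cell of $\eta\bar y$ then has $u=0$, or else the tail of $e$ lies in $D(\bar y)$. In both cases $H_{D(\bar y)}$ fixes the entry. It fixes the value cells and the sum cells by the definition of the support.
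\end{proof}

\subsection{Families.}
A \emph{symmetric family} consists of symbolic matrices $M_b$, one for each $b\in\bbA^W$. They have the same universe $X$ and the same sets $\Var$, $\Row$ and $\Col$, and their ternary relations $R_b$ satisfy the following conditions.
\begin{enumerate}
\item[(S1)] Every element of $X$ consists of an arbitrary \emph{label} and a tuple of at most nine cells. The group $\Gamma$ acts on the cells and fixes the labels, and this action preserves $\Var$, $\Row$ and $\Col$.
\item[(S2)] Every $\gamma\in\Gamma$ maps $R_b$ onto $R_{b+\partial\gamma}$.
\item[(S3)] Whether a triple $\bar x$ belongs to $R_b$ depends only on the restriction of $b$ to $D(\bar x)$.
\end{enumerate}
Here the support of a tuple over $X$ is the support of the tuple of all its cells. A tuple of at most $k$ elements has at most $\kappa$ cells. We call $b$ \emph{twisted} if $\sum_vb(v)=\tau$.

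\section{Symmetric families are indistinguishable}\label{sec:game}

The goal of this section is the following theorem.

\begin{thm}\label{thm:game}
In every symmetric family, $M_0\equiv_kM_b$ for every twisted $b$.
\end{thm}

We first describe Duplicator's partitions. We then construct her matrix $S$, separately for the prime $q$ and for all other primes.

\subsection{Positions and partitions.}
A position $(\bar a,\bar a')$ on $M_0$ and $M_b$ is \emph{good} if there is $\gamma\in\Gamma$ with $\bar a'=\gamma\bar a$ and $\partial\gamma=b$ on $D(\bar a)$. The empty position is good, and a good position remains good when pebbles are picked up. A good position is a partial isomorphism: by (S2), $\gamma$ is an isomorphism from $M_0$ to $M_{\partial\gamma}$, and by (S3), $R_{\partial\gamma}$ and $R_b$ agree on triples from $\bar a'$. It is therefore enough to show that Duplicator can keep the position good.

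Suppose that Spoiler has chosen $r$ and $\ell$ and has picked up $2\ell$ pairs of pebbles. Let $(\bar a,\gamma\bar a)$ be the remaining good position, and put $D=D(\bar a)$ and $H=H_D$. For each node $s$ choose a vertex $z_s\notin D$ over $s$. Let $z$ be the vertex chosen over the root, and let $\mathbf 1_z\in\bbA^W$ be its indicator function.

We normalize the position as follows. Take $\eta$ from Lemma~\ref{lem:support}. The function $b-\partial\gamma$ vanishes on $D$ and has sum $\tau$. Since $G-D$ is connected, there is $h\in H$ with $b-\partial\gamma+\partial h=\tau\mathbf 1_z$. Apply the isomorphism $\eta$ to the first structure and the isomorphism $h\eta\gamma^{-1}$ to the second. They yield $M_0$ and $M_{\tau\mathbf 1_z}$, and both pebbled tuples become $\eta\bar a$. Because $\partial$ is a homomorphism and supports are invariant, good positions on the old pair of structures correspond to good positions on the new pair. We may thus assume that
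\[
b=\tau\mathbf 1_z,\qquad \bar a'=\bar a,\qquad\text{and $H$ fixes $\bar a$.}
\]

For $\bar u\in X^\ell\times X^\ell$, the \emph{block} of $\bar u$ is
\[
P=\{h\bar u : h\in H\text{ and }\partial h=0\text{ on }D(\bar a\bar u)\}.
\]
The set $D(\bar a\bar u)$ is constant on the $H$-orbit of $\bar u$. Hence the blocks form a partition, and we may write $D_P$ for $D(\bar a\bar u)$. It contains $D$ and has size at most $\Delta$. For $g\in H$, the set $gP$ is again a block, and it depends only on the restriction of $\partial g$ to $D_P$.

There is $g\in H$ with $\partial g=b$ on $D_P$: take any $z'\notin D_P$ and solve $\partial g=\tau\mathbf 1_z-\tau\mathbf 1_{z'}$ in $G-D$. Define $f(P)=gP$. On the blocks with a given set $D_P$, the map $f$ is the action of a single element of $H$, so $f$ is a bijection. If $\bar u\in P$ and $\bar u'\in f(P)$, then $\bar u'=g'\bar u$ for some $g'\in H$ with $\partial g'=b$ on $D_P$. Thus $(\bar a\bar u,\bar a\bar u')$ is good.

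Duplicator plays this partition on both sides, together with $f$. It remains to find an invertible $S$ over $\bbF_r$ with
\begin{equation}\label{eq:similar}
SI_P=I_{f(P)}S\qquad\text{for every block }P.
\end{equation}
Let $\rho(g)$ be the permutation matrix of $g\in H$ on $X^\ell$, which maps the unit vector of $\bar y$ to that of $g\bar y$. Then $\rho(g)I_P=I_{gP}\,\rho(g)$.

\subsection{The prime $q$.}\label{sec:same}

\begin{prop}\label{prop:same}
If $r=q$, there is an invertible matrix $S$ that satisfies~\eqref{eq:similar}.
\end{prop}
\begin{proof}
A \emph{pattern} is a subtree $\Theta$ of $T$ that contains the root and exactly $q$ children of each of its nodes of depth less than $L$. We use that
\[
\binom dq\equiv1\pmod q\qquad\text{and}\qquad\binom{d-1}{q-1}\equiv0\pmod q.
\]
These numbers are $3$ and $2$ for $q=2$, and $10$ and $6$ for $q=3$. By the first congruence and induction on the depth, the number of patterns is $1$ modulo $q$.

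Define $g_\Theta\in H$ as follows. For each $s\in\Theta$ of depth $i\ge1$, with parent $s'$, it has the value $-q^{L-i}$ on the edge from $z_s$ to $z_{s'}$. It vanishes on all other edges. Then $\partial g_\Theta$ equals $\tau$ at $z$, equals $-1$ at $z_s$ for each leaf $s\in\Theta$, and is zero elsewhere. Put
\[
S=\sum_\Theta\rho(g_\Theta).
\]
As $H$ is an abelian $q$-group, the matrices $\rho(g)-I$ are nilpotent over $\bbF_q$ and commute. So $S$ is the identity plus a nilpotent matrix, and it is invertible.

Fix a block $P$ and $\bar x,\bar y\in X^\ell$. The entry of $SI_P-I_{f(P)}S$ at $(\bar x,\bar y)$ is
\begin{equation}\label{eq:entry}
\sum_\Theta\Bigl(I_{g_\Theta P}(\bar x,g_\Theta\bar y)-I_{f(P)}(\bar x,g_\Theta\bar y)\Bigr).
\end{equation}
Let $U$ consist of the nodes of the cells of $\bar y$ and the nodes under the vertices of $D_P$. Then $|U|\le\kappa+\Delta<L$. Let $U^+$ consist of the nodes of $U$ and their children. The set $\Theta\cap U^+$ determines $g_\Theta$ on $E_s$ for all $s\in U$. It therefore determines $g_\Theta\bar y$ and $g_\Theta P$, and so the summand in~\eqref{eq:entry}. We group the patterns by this set and show that each group contributes zero.

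If the patterns of a group contain no leaf of $T$ that lies in $U$, then $\partial g_\Theta=b$ on $D_P$. Hence $g_\Theta P=f(P)$, and the summand is zero.

Otherwise they all contain a leaf $s_L\in U$, and with it the path $s_0,\dots,s_L$ from the root. For $s\in U$ let $i(s)$ be the largest $i$ such that $s$ lies in the subtree rooted at $s_i$. Since $|U|<L$, some $i<L$ is not of the form $i(s)$. Consider the $d-1$ subtrees rooted at the children of $s_i$ other than $s_{i+1}$. Neither these subtrees nor $s_i$ meet $U$, so the subtrees do not meet $U^+$. A pattern of the group enters exactly $q-1$ of them. This choice, and the choice of the pattern inside them, is free and independent of the rest of the pattern. The size of the group is thus a multiple of $\binom{d-1}{q-1}$, which is zero in $\bbF_q$.
\end{proof}

\subsection{The other primes.}\label{sec:other}

Let $r\ne q$; this includes $r=p$. Let $\Omega$ be the algebraic closure of $\bbF_r$, and let $\xi\in\Omega$ be a primitive $q^{L+1}$-th root of unity. Let $E'$ be the edge set of $G-D$, so that $H=\bbA^{E'}$. We identify $\chi\in\bbA^{E'}$ with the character $g\mapsto\xi^{\chi\cdot g}$ of $H$, where the dot is the standard inner product. Under $\rho$, the space $\Omega^{X^\ell}$ is the direct sum of the eigenspaces $V_\chi$.

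Call $\chi$ \emph{visible} if $V_\chi\ne0$. A visible character is trivial on the stabilizer of some $\bar y\in X^\ell$. This stabilizer contains every $g\in H$ that vanishes on $E_s$ for all nodes $s$ of cells of $\bar y$. Hence a visible $\chi$ is supported on the union of at most $\kappa$ sets $E_s$.

For $\lambda\in\bbA^{W\setminus D}$ define $\partial^*\lambda\in\bbA^{E'}$ to have the value $\lambda(v)-\lambda(v')$ on the edge from $v$ to $v'$. Then $\partial^*\lambda\cdot g=\lambda\cdot\partial g$ for all $g\in H$. Call $\lambda$ \emph{small} if it has at most $\Delta$ nonzero values.

\begin{lem}\label{lem:potential}
There is a function $\varphi$ from the visible characters to $\bbA$ such that
\[
\varphi(\chi+\partial^*\lambda)=\varphi(\chi)+\lambda(z)
\]
whenever $\lambda$ is small and both $\chi$ and $\chi+\partial^*\lambda$ are visible.
\end{lem}
\begin{proof}
View each such pair $(\chi,\lambda)$ as an arc from $\chi$ to $\chi+\partial^*\lambda$ with value $\lambda(z)$. Replacing $\lambda$ by $-\lambda$ reverses the arc and negates its value. So $\varphi$ exists if the values sum to zero along every closed walk.

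Let $\chi_0,\dots,\chi_n=\chi_0$ be a closed walk with steps $\lambda_1,\dots,\lambda_n$, and put $\Lambda_j=\lambda_1+\dots+\lambda_j$. Then $\partial^*\Lambda_j=\chi_j-\chi_0$. In particular $\Lambda_n$ is constant, because $G-D$ is connected. Suppose, for a contradiction, that this constant is not zero, and put
\[
C_j=\{s\in T:\Lambda_j(z_s)=0\}.
\]
Then $C_0=T$ and $C_n=\emptyset$, and consecutive sets differ in at most $\Delta$ nodes. So the sizes $|C_j|$ take at least $|T|/\Delta\ge3^L/\Delta$ different values.

If an edge $ss'$ of $T$ has exactly one endpoint in $C_j$, then $\chi_j-\chi_0$ is nonzero on the edge between $z_s$ and $z_{s'}$. As $\chi_j$ and $\chi_0$ are visible, there are $2\kappa$ nodes that cover all such edges of $T$. There are thus at most $\beta=2\kappa(d+1)$ of them. The indicator function of $C_j$ is a constant, $0$ or $1$, plus a signed sum of the indicator functions of the subtrees below these edges. The subtrees rooted at non-root nodes have only $L$ different sizes. Hence $|C_j|$ takes at most $2(2L+1)^\beta$ values, which contradicts~\eqref{eq:L}.
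\end{proof}

\begin{prop}\label{prop:other}
If $r\ne q$, there is an invertible matrix $S$ that satisfies~\eqref{eq:similar}.
\end{prop}
\begin{proof}
By the Noether--Deuring theorem, two tuples of matrices over $\bbF_r$ that are simultaneously similar over $\Omega$ are so over $\bbF_r$. We may therefore work over $\Omega$. Let $S$ act on $V_\chi$ as the nonzero scalar $\xi^{\tau\varphi(\chi)}$.

Fix a block $P$. Decompose $I_P=\sum_\psi I_\psi$ into nonzero eigenvectors for conjugation by $H$, so that $\rho(g)I_\psi\rho(g)^{-1}=\xi^{\psi\cdot g}I_\psi$. The matrix $I_P$ is fixed by every $g\in H$ with $\partial g=0$ on $D_P$. So each $\psi$ that occurs factors through the homomorphism from $H$ to $\bbA^{D_P\setminus D}$ given by $\partial$. A character of a subgroup of a finite abelian group extends to the whole group. Hence $\psi=\partial^*\lambda_\psi$ for some $\lambda_\psi$ supported on $D_P\setminus D$, and $\lambda_\psi$ is small.

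Take $g\in H$ with $\partial g=\tau\mathbf 1_z$ on $D_P$. Then $\psi\cdot g=\tau\lambda_\psi(z)$, and so
\[
I_{f(P)}=\rho(g)I_P\rho(g)^{-1}=\sum_\psi\xi^{\tau\lambda_\psi(z)}I_\psi.
\]
On the other hand, $I_\psi$ maps $V_\chi$ into $V_{\chi+\psi}$. If it is nonzero on $V_\chi$, then both characters are visible. Lemma~\ref{lem:potential} thus gives $SI_\psi=\xi^{\tau\lambda_\psi(z)}I_\psi S$. Summing over $\psi$ yields~\eqref{eq:similar}.
\end{proof}

Propositions~\ref{prop:same} and~\ref{prop:other} complete Duplicator's move, and with it the proof of Theorem~\ref{thm:game}.

\section{From recursive computations to symbolic matrices}\label{sec:system}

We next show that the noncommutative rank detects the twist.

\begin{thm}\label{thm:ranks}
There is a symmetric family such that $\ncrk_\bbF(M_0)\ne\ncrk_\bbF(M_b)$ for some twisted $b$.
\end{thm}

We describe the matrices as homogeneous linear systems over the free skew field $\bbK$, generated over $\bbF$ by all variables introduced below. Equations are rows, unknowns are columns, and coefficients multiply the unknowns from the left. For the moment a coefficient may be $0$, $\pm1$, or a variable with a sign. The system simulates a program that traverses $T$ and multiplies the numbers $\zeta^{b(v)}$. We first define the elementary moves of this program and then its recursive calls.

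\subsection{States and moves.}
The \emph{shape} of a cell is obtained by erasing $a$, or by erasing $u_1,\dots,u_t$. A \emph{register} is the set of all cells of one shape, and a \emph{state space} is a product of registers. The empty product has one element. State spaces are invariant under $\Gamma$. We regard a vector $\vm\in\bbK^Y$ over a state space $Y$ as a formal linear combination of the tuples in $Y$.

The \emph{weight} of a cell is
\[
\wt\cell{e,a}=\zeta^a,\qquad
\wt\cell{v,J,a}=\zeta^{-a},\qquad
\wt\bigl(\cell s(e_1,u_1)\cdots(e_t,u_t)\bigr)=u_1\cdots u_t.
\]
The weight of a tuple is the product of the weights of its cells, and $\wt(\vm)=\sum_y\wt(y)\vm(y)$. Weights are not invariant under $\Gamma$. They occur only in the analysis, not in the system.

Each register has a \emph{standard vector}. It is $\cell{e,0}$ for a value register, $\cell{v,J,0}$ for a sum register, and
\[
\sum_{u\in\{0,1\}^t}(-1)^{t-|u|}\,\cell s(e_1,u_1)\cdots(e_t,u_t)
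\]
for a stack register, where $|u|$ is the number of ones in $u$. The standard vector $\sigma_Y$ of a state space is the tensor product of those of its registers.

A \emph{move} leads from a state space $Y$ to a state space $Y'$. It changes some registers as shown in the following table and keeps the others.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l|l}
\text{move}&\text{input}&\text{output}&\text{condition}\\\hline
\mathsf{new}&\text{nothing}&\cell s&\\
\mathsf{drop}&\cell s&\text{nothing}&\\
\mathsf{open}&\text{nothing}&\cell{v,\emptyset,0}&\\
\mathsf{read}&\cell{v,J,a}\,\cell{e,a'}&\cell{v,J\cup\{e\},a-a'}&e\notin J\text{ enters }v\\
\mathsf{write}&\cell{v,J,a}&\cell{v,J\cup\{e\},a+a'}\,\cell{e,a'}&e\notin J\text{ leaves }v\\
\mathsf{close}&\cell{v,E(v),a}&\text{nothing}&\\
\mathsf{push}&w\,\cell{e,a}&w(e,u+\zeta^a)-w(e,u)&\\
\mathsf{pop}&w(e,u+\zeta^a)-w(e,u)&w\,\cell{e,a}&
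\end{array}
\]
The shapes are fixed by the move. An \emph{instance} $\iota$ of the move chooses the parameters $a$, $a'$, $u$ and $w$ that occur in its line, and a cell in each unchanged register. It has an input $\inp(\iota)\in\bbZ^Y$ and an output $\outp(\iota)\in\bbZ^{Y'}$, both with coefficients in $\{0,\pm1\}$.

We name an instance by its unchanged cells, together with $\cell{v,J,a}$ and $\cell{e,a'}$ for $\mathsf{read}$ and $\mathsf{write}$, with $\cell{v,E(v),a}$ for $\mathsf{close}$, and with $w(e,u)$ and $\cell{e,a}$ for $\mathsf{push}$ and $\mathsf{pop}$. Then $\Gamma$ permutes the instances, and this action commutes with $\inp$ and $\outp$. For $\mathsf{push}$ and $\mathsf{pop}$, the reason is that $\gamma$ multiplies the difference $\zeta^a$ between the two last coordinates by $\zeta^{g_e}$, and it also replaces $a$ by $a+g_e$. For the other moves it is immediate.

The \emph{equations of the move} relate a vector of unknowns $\vm\in\bbK^Y$ to a vector of unknowns $\vm'\in\bbK^{Y'}$. They use a further unknown $\omega(\iota)$ for each instance, and they state, coordinate by coordinate, that
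\[
\vm=\sum_\iota\inp(\iota)\,\omega(\iota),\qquad\vm'=\sum_\iota\outp(\iota)\,\omega(\iota).
\]
A move $\mathsf{close}$ has one more equation for each instance. This equation is $\omega(\iota)=0$ if $a\ne b(v)$, and it is the trivial equation if $a=b(v)$. Nothing else in the construction depends on $b$.

\begin{lem}\label{lem:move}
\begin{enumerate}
\item Every solution of the equations of a move satisfies $\wt(\vm')=\wt(\vm)$, except that $\wt(\vm')=\zeta^{b(v)}\wt(\vm)$ for $\mathsf{close}$.
\item If $b=0$, then for every $c\in\bbK$ there is a solution with $\vm=\sigma_Yc$ and $\vm'=\sigma_{Y'}c$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), compare the weights of $\inp(\iota)$ and $\outp(\iota)$. For $\mathsf{push}$ and $\mathsf{pop}$ they agree because
\[
\wt(w)(u+\zeta^a)-\wt(w)\,u=\wt(w)\,\zeta^a.
\]
For $\mathsf{read}$ and $\mathsf{write}$ they agree because $\zeta^{-a}\zeta^{a'}=\zeta^{-(a-a')}$ and $\zeta^{-a}=\zeta^{-(a+a')}\zeta^{a'}$. The moves $\mathsf{new}$, $\mathsf{drop}$ and $\mathsf{open}$ add or remove a cell of weight one. For $\mathsf{close}$, only instances with $a=b(v)$ contribute, and they remove a cell of weight $\zeta^{-b(v)}$.

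For (2), let $\omega$ vanish unless the parameters among $a$, $a'$ and $u$ are all zero. On the remaining instances, let it be $c$ times the product of the coefficients that $w$, if present, and the unchanged cells have in their standard vectors. For $\mathsf{push}$ and $\mathsf{pop}$, note that appending $(e,1)-(e,0)$ to the standard vector of a stack register gives the standard vector of the longer register.
\end{proof}

\subsection{The program of a node.}
For a non-root node $s$, order the edges that leave the vertices over $s$, first by tail and then by head. Let $Y_s$ be the stack register with node $s$ and this sequence of edges. For the root, let $Y_s$ be the empty product. The \emph{program} of a node $s$ with children $s_1,\dots,s_d$ is the following sequence of moves from $Y_{s_1}\times\dots\times Y_{s_d}$ to $Y_s$. For a leaf it starts from the empty product.
\begin{enumerate}
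\item Create two empty stacks with node $s$, the \emph{buffer} and the \emph{result}.
\item For each vertex $v$ over $s$, in order, do the following.
\begin{enumerate}
\item Open $v$.
\item Take in turn each edge $e$ that enters $v$. It lies on the stack of one child. Pop the entries above $e$ one at a time, pushing each onto the buffer. Pop $e$ and read it. Return the entries from the buffer to the child's stack in the same way.
\item For each edge that leaves $v$, in order, write it and push it onto the result.
\item Close $v$.
\end{enumerate}
\item Drop the children's stacks and the buffer, which are now empty. If $s$ is the root, drop the result as well.
\end{enumerate}
At any time there are at most $d+2$ stack registers, one sum register and one value register. So states and instances are named by at most $d+4\le9$ cells.

\subsection{Recursive calls.}
By induction from the leaves, we define a system $\Sigma_s$ for each node $s$. It has a distinguished \emph{input} unknown $c$ and a distinguished \emph{output} vector of unknowns in $\bbK^{Y_s}$.

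Let $Z_0$ be the empty product, and let $\vm_0\in\bbK^{Z_0}$ be the input $c$. If $s$ has children $s_1,\dots,s_d$, put $Z_i=Y_{s_1}\times\dots\times Y_{s_i}$ and introduce a vector of unknowns $\vm_i\in\bbK^{Z_i}$ for $1\le i\le d$.

We would like to run $\Sigma_{s_i}$ once for each $y\in Z_{i-1}$, with input $\vm_{i-1}(y)$ and output $\vm_i(y,\cdot)$. But the unknowns of these copies would carry the cells of $y$ in their names, and the names would grow with the depth of the recursion. We run $\Sigma_{s_i}$ on generic linear combinations instead. For each \emph{number} $j$ with $1\le j\le|Z_{i-1}|$, take a new copy of $\Sigma_{s_i}$, with input $c_j$ and output $\vo_j$. Take new variables $x_{j,y}$ for $y\in Z_{i-1}$, and add the equations
\begin{equation}\label{eq:call}
c_j=\sum_{y\in Z_{i-1}}x_{j,y}\,\vm_{i-1}(y),\qquad
\vo_j(w)=\sum_{y\in Z_{i-1}}x_{j,y}\,\vm_i(y,w)\quad(w\in Y_{s_i}).
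\end{equation}
The numbers $i$ and $j$ become part of the labels in the copy. The cells in its names stay as they are.

Finally, add the equations of all moves in the program of $s$, with a new vector of unknowns after each move. The program starts from $\vm_d$, or from $\vm_0$ if $s$ is a leaf. Its last vector is the output of $\Sigma_s$.

Let $b[s]$ be the sum of $b(v)$ over all vertices $v$ that lie over the subtree rooted at $s$.

\begin{prop}\label{prop:system}
\begin{enumerate}
\item In every solution of $\Sigma_s$ with input $c$, the output has weight $\zeta^{b[s]}c$.
\item If $b=0$, then for every $c\in\bbK$ there is a solution with input $c$ and output $\sigma_{Y_s}c$.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction on the height of $s$. For (1), fix a child $s_i$ and put $\alpha=\zeta^{b[s_i]}$. By induction, $\wt(\vo_j)=\alpha c_j$ for every $j$. The weights and $\alpha$ are central in $\bbK$, so~\eqref{eq:call} gives
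\[
\sum_{y\in Z_{i-1}}x_{j,y}\Bigl(\sum_{w\in Y_{s_i}}\wt(w)\,\vm_i(y,w)-\alpha\,\vm_{i-1}(y)\Bigr)=0
\qquad\text{for every }j.
\]
The matrix $(x_{j,y})$ is square and its entries are distinct variables. It specializes to a permutation matrix, so it is invertible over $\bbK$ by (F1). Hence the expression in parentheses vanishes for each $y$. Multiplying it by $\wt(y)$ and summing over $y$ gives $\wt(\vm_i)=\alpha\wt(\vm_{i-1})$.

The program of $s$ thus starts from a vector of weight $c\prod_i\zeta^{b[s_i]}$, where the product is empty for a leaf. It closes each vertex over $s$ exactly once. Lemma~\ref{lem:move}(1) now gives the claim.

For (2), put $\vm_i=\sigma_{Z_i}c$, and define $c_j$ and $\vo_j$ by~\eqref{eq:call}. Since $\sigma_{Z_i}=\sigma_{Z_{i-1}}\otimes\sigma_{Y_{s_i}}$ has integer coefficients, we get $\vo_j=\sigma_{Y_{s_i}}c_j$. By induction, every copy has a solution with this input and output. Lemma~\ref{lem:move}(2) extends these solutions through the program of $s$.
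\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ranks}]
The output of the system of the root is a single unknown $o$. Add the equation $o=c$, where $c$ is the input, and call the matrix of the resulting system $N_b$. Let $N_b'$ have the further equation $c=0$.

Fix a twisted $b$. By Proposition~\ref{prop:system}(1), every solution of $N_b$ satisfies $c=\zeta^\tau c$. As $\zeta^\tau\ne1$, this forces $c=0$. So $N_b$ and $N_b'$ have the same solutions and the same rank. By Proposition~\ref{prop:system}(2), the system $N_0$ has a solution with $c=1$. So $N_0'$ has larger rank than $N_0$. It follows that $N_0$ and $N_b$ have different ranks, or $N_0'$ and $N_b'$ do. Keep the family for which this happens.

We convert its members to the format of Section~\ref{sec:prelim}. For each unknown $y$, add an unknown $y^-$ and the equation $y+y^-=0$, and replace each negative multiple of $y$ by the corresponding positive multiple of $y^-$. This raises all ranks by the same number. Then multiply all constant coefficients by a new variable $x_0$, which preserves the ranks by (F1).

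It remains to check that the result is a symmetric family. The rows, columns and variables do not depend on $b$, and each is named by a label and at most nine cells. This gives (S1). The equations~\eqref{eq:call} are invariant under $\Gamma$, which fixes $j$ and permutes the tuples $y$ and the cells $w$. The equations of the moves are invariant too, except for the extra equations of $\mathsf{close}$. Such an equation has a nonzero coefficient exactly when its cell $\cell{v,E(v),a}$ satisfies $a\ne b(v)$. The element $\gamma$ replaces $a$ by $a+\partial\gamma(v)$, which gives (S2). The vertex $v$ lies in the support of this cell, which gives (S3).
\end{proof}

We can now assemble the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:pair} and Theorem~\ref{thm:main}(2)]
Take the family and the twisted $b$ of Theorem~\ref{thm:ranks}, and let $t$ be the larger of the two ranks. Replace every member $M_{b'}$ of the family by $M_{b'}^{[t]}$. Name each new row and column by a label alone. Each new variable occurs in one old row or one old column; give it a new label and the cells of that row or column, using the same label along each orbit of old rows or columns within a given new column or row. The result is again a symmetric family.

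By Theorem~\ref{thm:game}, $M_0^{[t]}\equiv_kM_b^{[t]}$. By Lemma~\ref{lem:border}, exactly one of the two matrices is nonsingular over $\bbF$, and by (F2) the same holds over every field of characteristic $p$. This proves Theorem~\ref{thm:pair}. Since $k$ was arbitrary, Theorem~\ref{thm:LA} gives the second part of Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusions and future work}\label{sec:conclusions}

The noncommutative rank has the same polynomial-time complexity over $\bbQ$ and over finite fields, but its descriptive complexity differs. Over $\bbQ$, counting and fixed points suffice. Over a finite field, no linear-algebraic operators on ordered tuples of matrices suffice, whatever their characteristic. The source of the extra power is that an unordered set of variables provides generic linear combinations, which replace an unordered index set by an ordered one.

Our results leave three questions open. First, the variables in~\eqref{eq:call} have coefficient matrices of large rank. We do not know whether the case of rank one, that is, linear matroid intersection over a finite field, is definable in rank logic. Second, our lower bound concerns operators over fields. It does not cover logics that can solve linear equations over $\bbZ$ or over arbitrary finite rings. Third, our matrices are very large compared with $k$, and we have not determined how many pebbles are needed, as a function of the size of the matrix, to determine its rank.

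\end{document}
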